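\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[A question of Khanin]
{A non-elliptic billiard table that shares a caustic with one of its caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct three nested $C^\infty$ convex curves, none of them an ellipse, each of which is a billiard caustic of those that surround it. Hence a question asked by K.~Khanin in 2019 has a negative answer. The same construction gives a non-elliptic convex body in the plane for which a floating body of a floating body is again a floating body.
\end{abstract}

\maketitle

\section{Introduction}

By an {\it oval} we mean a closed convex $C^\infty$ curve of positive curvature in $\R^2$ that surrounds the origin. An oval $\Gamma'$ lying inside an oval $\Gamma$ is a {\it caustic} of $\Gamma$ if every line tangent to $\Gamma'$ is still tangent to $\Gamma'$ after the billiard reflection in $\Gamma$.

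Caustics are plentiful. Every oval has uncountably many of them, \cite{La}, and every oval is a caustic of each curve traced by stretching a closed string around it, \cite{Ta}. Ellipses have a much more special property. In a family of confocal ellipses, each member is a caustic of {\it all} the larger ones, so a caustic of a caustic is again a caustic.

In 1950 H.~Poritsky proved a converse, \cite{Po} (see also \cite{Am}). If an inner neighborhood of $\Gamma$ is foliated by caustics, and of any two of them the smaller is a caustic of the larger, then $\Gamma$ is an ellipse. In 2019 K.~Khanin asked whether one such pair is enough: {\it if $\Gamma$ has two nested caustics, the smaller of which is a caustic of the larger, must $\Gamma$ be an ellipse?} The question is recorded as the first problem of A.~Glutsyuk in \cite{BFG}.

Much is now known about the Birkhoff conjecture, in which Poritsky's second hypothesis is dropped. Versions of it were proved near ellipses in \cite{ADK}, \cite{KS}, \cite{Hu}, and for centrally symmetric tables in \cite{BM}. The recent preprint \cite{OA} treats every oval with a collar foliated by caustics. All these results use infinitely many caustics, and they leave Khanin's question open.

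We show that the answer is negative, even for tables close to a disc.

\begin{theorem}\label{main}
Arbitrarily $C^\infty$-close to any three concentric circles of radii $r_1<r_2<r_3$, there are ovals $\Gamma_1,\Gamma_2,\Gamma_3$, none of which is an ellipse, such that $\Gamma_i$ is a caustic of $\Gamma_j$ whenever $i<j$.
\end{theorem}

The proof also works when strings of constant length are replaced by caps of constant area.

\begin{theorem}\label{outer}
Arbitrarily $C^\infty$-close to any three concentric circles of radii $r_1<r_2<r_3$, there are ovals $\Gamma_1,\Gamma_2,\Gamma_3$, none of which is an ellipse, such that for each pair $i<j$ all tangent lines of $\Gamma_i$ cut off the same area from $\Gamma_j$.
\end{theorem}

\begin{remark}
In Theorem \ref{outer}, $\Gamma_j$ is an invariant curve of the outer billiard around $\Gamma_i$, so the outer billiard version of the question has a negative answer too. Equivalently, the body $K$ bounded by $\Gamma_3$ satisfies $(K_a)_b=K_c$ for some $a,b,c>0$, where $K_a$ denotes the convex floating body. In both theorems the curves have the symmetries of a regular $m$-gon. One can take $m$ even, which makes them centrally symmetric. We do not know whether real-analytic examples exist.
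\end{remark}

Our proof resembles the scheme by which F.~Nazarov, D.~Ryabogin and A.~Zvavitch answered Klee's question on maximal sections, \cite{NRZ}. They write the constancy of a maximal function as two integral equations with moving endpoints, solve these near the round body up to finitely many scalar obstructions, and remove the obstructions by a topological argument. Being a caustic is also the constancy of a maximal function, and our proof has three analogous steps. Only one obstruction is left here, so the intermediate value theorem takes the place of the Borsuk--Ulam theorem.

The middle step needs different tools. The equations in \cite{NRZ} are of Volterra type, whereas ours run around a circle and have small divisors. We fix a rotation number and let a constant of the problem adjust. This is standard in KAM theory, \cite{He}, and was done for the Barker--Larman problem in \cite{BL}. We take this number badly approximable, so that the loss caused by the small divisors is exactly balanced by a gain of one derivative; a similar device is used for wave equations in \cite{Ba}. The operator that remains is small on high frequencies in any fixed Sobolev norm, but not in all of them at once. To reach $C^\infty$ we combine the sparseness of the small divisors with van der Corput's lemma.

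In Section 2 both theorems are reduced to one equation. In Section 3 we choose the circles to be perturbed, and in Section 4 we solve the equation. The Nash--Moser theorem and two technical lemmas are placed in the Appendix.

\section{Reduction to integral equations with moving endpoints}

Unless stated otherwise, functions are smooth functions on $\T=\R/2\pi\Z$, and closeness refers to the $C^\infty$ topology. Diffeomorphisms of $\T$ are identified with their lifts to $\R$. We write $\|\cdot\|_s$ for the norm in the Sobolev space $H^s(\T)$, and a dot denotes a first variation. The term {\it smooth tame} is recalled in the Appendix.

\begin{lemma}\label{maxfun}
Let the support functions $p$ of $\Gamma'$ and $h$ of $\Gamma$ be close to constants $r<R$. Put
$$
W(\theta,\delta)=2h(\theta)\sin\delta-\int\limits_{\theta-\delta}^{\theta+\delta}p,
\qquad M(\theta)=\max_{0\le\delta\le\pi/2}W(\theta,\delta).
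$$
Then $\Gamma'$ is a caustic of $\Gamma$ if and only if $M$ is constant.
\end{lemma}

\begin{proof}
We describe lines by their normal angles and their distances to the origin, as in \cite{BM}. Take the point of $\Gamma$ with outer normal angle $\theta$. The two lines through it with normal angles $\theta\pm\delta$ are exchanged by the reflection, and their distances to the origin are $h(\theta)\cos\delta\pm h'(\theta)\sin\delta$. Hence $\Gamma'$ is a caustic exactly when for every $\theta$ there is $\delta\in(0,\frac\pi2)$ with
$$
p(\theta\pm\delta)=h(\theta)\cos\delta\pm h'(\theta)\sin\delta .
$$
The sum and the difference of these equations are $\partial_\delta W=0$ and $\partial_\theta W=0$.

On $(0,\frac\pi2]$ we have $\partial_\delta^2W\le-2h\sin\delta+2\delta\max|p''|<0$. Also, $\partial_\delta W$ is positive at $\delta=0$ and negative at $\delta=\frac\pi2$. So the equation $\partial_\delta W=0$ singles out the point of maximum, which depends smoothly on $\theta$. At this point $\partial_\theta W=M'(\theta)$.
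\end{proof}

We now define an operator $S$ in two ways, one for each theorem.

\medskip

{\bf The string case.} The condition $M\equiv\ell$ is the pair of equations $W=\ell$, $\partial_\delta W=0$ for the unknown functions $h(\theta)$ and $\delta(\theta)$. With $e_\pm=\theta\pm\delta(\theta)$, they read
\begin{equation}\label{string}
\big(p(e_+)+p(e_-)\big)\tan\delta-\int\limits_{e_-}^{e_+}p=\ell,
\qquad h=\frac{p(e_+)+p(e_-)}{2\cos\delta}.
\end{equation}
We put $S(p,\ell)=h$.

\medskip

{\bf The area case.} Here we represent an oval by $p=\rho^2/2$, where $\rho$ is its radial function. The chord whose endpoints have polar angles $e_-<e_+$ cuts off the area $-\ell$, and has its midpoint at the polar angle $\theta$, when
\begin{equation}\label{area}
\begin{gathered}
\tfrac12\rho(e_+)\rho(e_-)\sin(e_+-e_-)-\int\limits_{e_-}^{e_+}p=\ell,\\
\rho(e_+)\sin(e_+-\theta)+\rho(e_-)\sin(e_--\theta)=0.
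\end{gathered}
\end{equation}
We let $S(p,\ell)(\theta)$ be one half of the squared distance from this midpoint to the origin. Chords that cut off a constant area touch their envelope at their midpoints, \cite{Ta}, so $S(p,\ell)$ represents the envelope.

\medskip

Let $p=p_0$ be a positive constant and let $\delta\in(0,\frac\pi2)$. Then $e_\pm=\theta\pm\delta$ is a solution with $\ell_0=2p_0(\tan\delta-\delta)$ in the string case and with $\ell_0=p_0(\sin2\delta-2\delta)$ in the area case. In both cases $\partial\ell_0/\partial\delta\ne0$. The operator $S$ divides the radius of the circle by $\cos\delta$ in the first case, and multiplies it by $\cos\delta$ in the second. We call $\delta$ the {\it angle} of the pair $(p_0,\ell_0)$.

\begin{lemma}\label{S}
In both cases the following holds near $(p_0,\ell_0)$.

1) The functions $S$ and $e_\pm$ are well-defined, and they are smooth tame functions of $(p,\ell)$. The construction commutes with rotations and reflections (a reflection exchanges $e_+$ and $e_-$).

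2) We have
\begin{equation}\label{dS}
\dot S(\theta)=A(\theta)\Big(\dot\ell+\int\limits_{e_-(\theta)}^{e_+(\theta)}\dot p\Big),
\end{equation}
where $A>0$ is a smooth tame function of $(p,\ell)$. At $(p_0,\ell_0)$ it equals $\frac1{2\sin\delta}$ in the string case and $\frac12\cot\delta$ in the area case.

3) At $(p_0,\ell_0)$, the variation $\dot p=\cos m\theta$, $\dot\ell=0$ gives
$$
\dot e_\pm=\pm E\cos m\theta+E'\sin m\theta,
$$
where, in the string case and in the area case respectively,
\begin{align*}
E&=-\frac{\cot\delta\cos m\delta}{p_0}+\frac{\sin m\delta}{mp_0\tan^2\delta},&E'&=0,\\
E&=\frac{\cot\delta\cos m\delta}{2p_0}-\frac{\sin m\delta}{2mp_0\sin^2\delta},&E'&=\frac{\tan\delta\sin m\delta}{2p_0}.
\end{align*}
\end{lemma}

\begin{proof}
The left hand sides of the first equation in (\ref{string}) and of (\ref{area}) are smooth tame functions of $p$ and of the unknowns. Their derivatives in the unknowns are multiplications by a function and by a $2\times2$ matrix function. At the circle these derivatives are
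$$
2p_0\tan^2\delta\cdot\dot\delta
\qquad\text{and}\qquad
\Big(-2p_0\sin^2\delta\,(\dot e_+-\dot e_-),\ \sqrt{2p_0}\cos\delta\,(\dot e_++\dot e_-)\Big).
$$
They remain invertible nearby, so 1) follows from Lemma \ref{NM} and local uniqueness. Linearizing the same equations in $p$ gives 3).

In the string case, 2) follows by varying the identity $W=\ell$ and using $\partial_\delta W=0$. This gives $A=1/(2\sin\delta(\theta))$.

In the area case, let $h$ be the support function of the envelope and let $L$ be the length of the chord. Varying the area of the cap while the direction of the chord stays fixed, we get $L\dot h=\dot\ell+\int_{e_-}^{e_+}\dot p$. Since $\dot h$ is the normal displacement of the envelope, $\dot S=2S\dot h/h$. Therefore
$$
A=\frac{2S}{hL}=\frac{2S}{\rho(e_+)\rho(e_-)\sin(e_+-e_-)}.\qedhere
$$
\end{proof}

Each theorem asks for a non-round solution of
\begin{equation}\label{goal}
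S(p,\ell_3)=S\big(S(p,\ell_1),\ell_2\big).
\end{equation}
Here $p$ represents $\Gamma_1$ in Theorem \ref{main} and $\Gamma_3$ in Theorem \ref{outer}. After a dilation, we may look for $p$ close to $1$. We attach the index $1$, $2$ or $3$ to $A$, $e_\pm$ and $E$ according to whether they belong to the pair $(p,\ell_1)$, $(S(p,\ell_1),\ell_2)$ or $(p,\ell_3)$. For $p=1$, denote the angles of these three pairs by $\alpha$, $\beta$, $\omega$. Then (\ref{goal}) becomes
\begin{equation}\label{pyth}
\cos\omega=\cos\alpha\cos\beta .
\end{equation}

We spend the constant $\ell_3$ on keeping the circle map $e_{3,+}\circ e_{3,-}^{-1}$ conjugate to the rotation by $2\omega$.

\begin{lemma}\label{rot}
Let $\omega\in(0,\frac\pi2)$ satisfy
\begin{equation}\label{dioph}
|k\sin k\omega|\ge c_0>0\qquad\text{for all}\quad k\in\Z\setminus\{0\}.
\end{equation}
For $p$ close to $1$, there are a number $\ell_3(p)$ and diffeomorphisms $\varphi,\psi$ of $\T$, all smooth tame in $p$, such that $\varphi-\id$ has mean zero and
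\begin{equation}\label{conj}
e_{3,\pm}(\psi(t))=\varphi(t\pm\omega).
\end{equation}
For $p=1$ we have $\varphi=\psi=\id$, and $\ell_3'(1)\dot p=0$ whenever $\dot p$ has mean zero. If $p$ is even and $\frac{2\pi}m$-periodic, then $\varphi-\id$ and $\psi-\id$ are odd and $\frac{2\pi}m$-periodic.
\end{lemma}

\begin{proof}
By Lemma \ref{herman},
$$
e_{3,+}\circ e_{3,-}^{-1}(\theta)=\lambda+\varphi(\varphi^{-1}(\theta)+2\omega),
$$
where $\lambda\in\R$ and $\varphi$ are smooth tame in $(p,\ell_3)$. If $(1,\ell_3)$ has the angle $\delta$, then $\lambda=2\delta-2\omega$, so $\partial\lambda/\partial\ell_3\ne0$. By Lemma \ref{NM}, the equation $\lambda=0$ defines $\ell_3(p)$. Now (\ref{conj}) holds with $\psi(t)=e_{3,+}^{-1}(\varphi(t+\omega))$.

Varying (\ref{conj}) at $p=1$, we obtain
\begin{equation}\label{phidot}
\dot\varphi(t+\omega)-\dot\varphi(t-\omega)=\dot e_{3,+}(t)-\dot e_{3,-}(t).
\end{equation}
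The left hand side has mean zero. If $\dot p$ has mean zero, then, by rotation invariance, the mean of the right hand side is $2\dot\ell_3\,\partial\delta/\partial\ell_3$. Hence $\dot\ell_3=0$.

Since $\omega/\pi$ is irrational, a conjugacy to the rotation is unique up to a shift of $t$, and the shift is fixed by the mean of $\varphi-\id$. For symmetric $p$, the maps $-\varphi(-t)$ and $\varphi(t+\frac{2\pi}m)-\frac{2\pi}m$ are conjugacies with the same normalization, so both equal $\varphi$. The symmetry of $\psi$ then follows from (\ref{conj}).
\end{proof}

It remains to find zeros of
$$
F(p,\ell_1,\ell_2)=S(p,\ell_3(p))-S\big(S(p,\ell_1),\ell_2\big).
$$
At the circles, Lemma \ref{S} gives in both cases
$$
\frac{2A_1A_2}{A_3}=Q:=\frac{\sin\omega}{\sin\alpha\sin\beta}.
$$
By (\ref{dS}), the derivative $\partial_pF$ at the circles multiplies $\cos k\theta$, $k\ge1$, by
\begin{equation}\label{mult}
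\frac{2A_3\sin k\omega}{k}\,(1-\mu_k),\qquad\text{where}\qquad
\mu_k=Q\,\frac{\sin k\alpha\,\sin k\beta}{k\sin k\omega}.
\end{equation}

\section{The choice of the circles}

We need circles for which $\mu_k=1$ holds for $k=m$ and for no larger multiple of $m$.

Fix angles $\alpha_*,\beta_*,\omega_*\in(0,\frac\pi2)$ that satisfy (\ref{pyth}) and for which $\kappa=\tan\alpha_*/\tan\beta_*$ is irrational. Up to dilation, the corresponding triples of concentric circles are dense among all such triples, so it suffices to prove the theorems for them. Let $Q_*$ be the corresponding value of $Q$. For a large integer $m$, put
$$
\gamma=\frac{\sqrt5-1}2,\qquad N=\Big\lfloor\frac{2\pi m}{Q_*}\Big\rfloor,\qquad
\nu=\frac1{N+\gamma},\qquad \omega=\frac{\pi(2n+\nu)}m,
$$
where the integer $n$ is chosen so that $|\omega-\omega_*|\le 2\pi/m$. Then
\begin{equation}\label{nu}
\sin jm\omega=\sin\pi j\nu\quad(j\in\Z),\qquad\text{and}\qquad \pi m\nu\to \tfrac12Q_*\quad\text{as}\quad m\to\infty.
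\end{equation}
We keep $\alpha$ as a free parameter and define $\beta=\beta(\alpha)$ by (\ref{pyth}).

\begin{lemma}\label{param}
For every sufficiently large $m$, the following holds.

1) Condition (\ref{dioph}) is satisfied with some $c_0=c_0(m)$. Moreover, $|k\sin k\omega|\ge m/3$ for $k=jm$ with $|j|>\frac1{2\nu}$.

2) There is $\alpha_0=\alpha_*+O(1/m)$ at which $1-\mu_m$ vanishes and changes sign, while $|\mu_{jm}|<1$ for all $j\ge2$.

3) With $\beta_0=\beta(\alpha_0)$, we have $\sin m\alpha_0\ne0$ and $|e^{im\omega}-e^{im(\pm\alpha_0\pm\beta_0)}|\ge\frac12$ for all four choices of the signs.
\end{lemma}

\begin{proof}
The number $\omega/\pi$ is a quadratic irrational, so (\ref{dioph}) follows from Liouville's theorem.

For integers $l\ge1$ and $l'$ we have $|l'-l\gamma|\,|l'+l(1+\gamma)|=|l'^2+ll'-l^2|\ge1$. It follows that $|l'-l\gamma|\ge\frac1{3l}$. Let $j>\frac1{2\nu}$, and let $l$ be the integer nearest to $j\nu$. Then $1\le l\le2j\nu$, and
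$$
j|\sin\pi j\nu|\ge2j|j\nu-l|=2j\nu\,|j-lN-l\gamma|\ge\frac{2j\nu}{3l}\ge\frac13 .
$$
This proves 1). For $2\le j<\frac1{2\nu}$ we have $j\sin\pi j\nu\ge2j^2\nu\ge8\nu$. Since $8\nu<\frac13$ for large $m$, we get
\begin{equation}\label{others}
|\mu_{jm}|\le\frac{Q}{8m\nu}=\frac\pi4+o(1)\qquad\text{for all}\quad j\ge2,
\end{equation}
as long as $\alpha=\alpha_*+O(1/m)$. In the same range of $\alpha$, (\ref{nu}) gives
$$
\mu_m=2\sin m\alpha\,\sin m\beta+o(1).
$$

The function $2\sin x_1\sin x_2-1$ on $\T^2$ vanishes at the point $P=(\frac\pi2,\frac\pi6)$, and its derivative at $P$ in the direction $(1,-\kappa)$ is not zero. Fix $x_0>0$ with $(1+\kappa)x_0<\frac1{30}$ such that this function has opposite signs at the points $P\pm x_0(1,-\kappa)$.

Put $\alpha=\alpha_*+x/m$. Since $\beta'(\alpha)=-\tan\alpha/\tan\beta$, the curve $x\mapsto(m\alpha,m\beta)\in\T^2$ has velocity $(1,-\kappa+O(1/m))$ for bounded $x$. The linear flow with velocity $(1,-\kappa)$ is minimal. Hence, for every $\eta>0$, there is $Y$ independent of $m$ such that, for large $m$, our curve comes $\eta$-close to $P$ at some time $x_*\in[0,Y]$. If $\eta$ is small and $m$ is large, then $1-\mu_m$ has opposite signs at the times $x_*\pm x_0$. Being real-analytic, it has a zero between them at which it changes sign. Together with (\ref{others}), this proves 2).

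At this zero, each coordinate of $(m\alpha_0,m\beta_0)$ is within $\frac1{20}$ of the corresponding coordinate of $P$. So, modulo $2\pi$, the numbers $m(\pm\alpha_0\pm\beta_0)$ are within $\frac1{10}$ of $\pm\frac\pi3$ or $\pm\frac{2\pi}3$. Since $e^{im\omega}\to1$, we obtain 3).
\end{proof}

\section{The construction}

We first write the equation $F=0$ with a free multiple of $\cos m\theta$ on the right hand side. Next, we rewrite its linearization in the variable $t$ of Lemma \ref{rot}, where four circle maps appear, and we check that these maps are curved. This lets us invert the linearized operator and solve the modified equation. Finally, we choose $\alpha$ so that the extra term vanishes.

The integer $m$ is large. It is fixed after Step 3, and from then on all constants may depend on it.

\medskip

{\bf Step 1}. Let $X$ be the space of smooth even $\frac{2\pi}m$-periodic functions. Let $X_*$ consist of those whose Fourier series contain only $\cos jm\theta$ with $j\ge2$. Denote by $\ell_1(\alpha)$ and $\ell_2(\alpha)$ the constants that give the angles $\alpha$ and $\beta(\alpha)$ when $p=1$. For
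$$
z=(\varepsilon,\alpha,v,\xi)\in\R\times\R\times X_*\times\R\qquad\text{close to}\qquad z_0=(0,\alpha_0,0,0),
$$
we put
$$
p=1+\varepsilon(\cos m\theta+v),\qquad\ell_1=\ell_1(\alpha),\qquad\ell_2=\ell_2(\alpha)+\varepsilon\xi .
$$
Then $F(p,\ell_1,\ell_2)$ belongs to $X$ and vanishes for $\varepsilon=0$. Hence it equals $\varepsilon G(z)$, where
$$
G(z)=\int\limits_0^1(\partial_\varepsilon F)(\tau\varepsilon,\alpha,v,\xi)\,d\tau
$$
is a smooth tame map with values in $X$. By (\ref{mult}),
\begin{equation}\label{G0}
G(0,\alpha,0,0)=\Theta_0(\alpha)\cos m\theta,\qquad
\Theta_0(\alpha)=\frac{2A_3\sin m\omega}m\,(1-\mu_m).
\end{equation}
We are going to solve
\begin{equation}\label{modified}
G(\varepsilon,\alpha,v,\xi)=\Theta\cos m\theta
\end{equation}
for $(v,\xi,\Theta)\in X_*\times\R\times\R$. The number $\Theta$ is our obstruction.

\medskip

{\bf Step 2}. The linearization of (\ref{modified}) in the unknowns is the equation
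\begin{equation}\label{lin}
\partial_pF\,\dot v+\partial_{\ell_2}F\,\dot\xi-\dot\Theta\cos m\theta=f,\qquad f\in X.
\end{equation}
Let $U$ be the odd primitive of $\dot v$, and let $u=U\circ\varphi$. Put
$$
\Delta u(t)=u(t+\omega)-u(t-\omega),\qquad w=\frac{A_2}{A_3}\circ\psi,\qquad\chi_\pm=e_{2,\pm}\circ\psi,
$$
$$
\cK u(t)=w(t)\int\limits_{\chi_-(t)}^{\chi_+(t)}A_1(\chi)\Big(U(e_{1,+}(\chi))-U(e_{1,-}(\chi))\Big)\,d\chi .
$$
We divide (\ref{lin}) by $A_3$ and substitute $\theta=\psi(t)$. By (\ref{dS}) and (\ref{conj}), the result is
\begin{equation}\label{lint}
\Delta u-\cK u+\ell_3'(p)\dot v-w\,\dot\xi-\frac{\cos m\psi}{A_3\circ\psi}\,\dot\Theta=\frac f{A_3}\circ\psi .
\end{equation}
The operator $\cK$ gains one derivative. Indeed, with $\sigma=(\sigma_1,\sigma_2)$ running over the four pairs of signs,
\begin{equation}\label{Kprime}
\Big(\frac{\cK u}w\Big)'=\sum_\sigma\frac{w_\sigma}w\,u\circ g_\sigma,
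\end{equation}
where
$$
g_\sigma=\varphi^{-1}\circ e_{1,\sigma_1}\circ\chi_{\sigma_2},\qquad
w_\sigma=\sigma_1\sigma_2\,w\,\chi_{\sigma_2}'\,(A_1\circ\chi_{\sigma_2}).
$$
At $z_0$ we have $|w_\sigma|=Q/2$. So $|w_\sigma|\le Q_*$ near $z_0$ when $m$ is large.

We now encode the three unknowns by one function $y\in X$. Write $y=y_0+y_1\cos mt+y_*$ with $y_*\in X_*$, and put
$$
\dot\xi=y_0,\qquad\dot\Theta=y_1,\qquad u=\Delta^{-1}y_*+q\sin mt,\qquad\dot v=(u\circ\varphi^{-1})'.
$$
Here $\Delta^{-1}\cos kt=\sin kt/(2\sin k\omega)$, so $\Delta^{-1}$ loses one derivative by (\ref{dioph}). The number $q=q(y)$ is determined by the condition $\int_\T(u\circ\varphi^{-1})\sin m\theta\,d\theta=0$, which says that $\dot v\in X_*$. For $\varphi$ close to $\id$, this is a bijection $y\mapsto(\dot v,\dot\xi,\dot\Theta)$ from $X$ onto $X_*\times\R\times\R$, and it is tame in $(z,y)$.

The left hand side of (\ref{lint}) becomes
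\begin{equation}\label{A}
\cA_zy=y-\cK\Delta^{-1}y_*+Ry,
\end{equation}
where
$$
Ry=q\,(\Delta-\cK)\sin mt+\ell_3'(p)\dot v-(1+w)\,y_0-\Big(\cos mt+\frac{\cos m\psi}{A_3\circ\psi}\Big)y_1 .
$$
At $z_0$ we have $q=0$ and $\ell_3'(1)\dot v=0$. Thus $\cA_{z_0}$ multiplies $1$ by $-A_2/A_3$, multiplies $\cos mt$ by $-1/A_3$, and multiplies $\cos jmt$, $j\ge2$, by $1-\mu_{jm}$. By Lemma \ref{param}, it is injective on even $\frac{2\pi}m$-periodic functions in $L^2$.

\medskip

{\bf Step 3}. For $\varepsilon=0$ the maps $g_\sigma$ are rotations. Therefore
$$
g_\sigma(t)=t+\sigma_1\alpha+\sigma_2\beta+\varepsilon\,\widehat g_\sigma(t),
$$
where $\widehat g_\sigma\in C^\infty(\T)$ depends continuously on $z$. We claim that, at $z_0$, each $\widehat g_\sigma$ is a {\it non-zero} linear combination of $\cos mt$ and $\sin mt$.

Let the dot stand for $\partial_\varepsilon$ at $z_0$. Then $\dot p=\cos m\theta$ and $\dot\ell_1=\dot\ell_2=\dot\ell_3=0$. By (\ref{dS}), the variation of $S(p,\ell_1)$ is $\frac2mA_1\sin m\alpha_0\cos m\theta$. So, by part 3) of Lemma \ref{S}, all the functions $\dot e_{1,\pm}$, $\dot e_{2,\pm}$, $\dot e_{3,\pm}$ are combinations of $\cos m\theta$ and $\sin m\theta$ whose coefficients stay bounded as $m\to\infty$. Equation (\ref{phidot}) gives
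$$
\dot\varphi(t)=\frac{E_3}{\sin m\omega}\,\sin mt .
$$
As $m\to\infty$, we have $\cos m\omega\to1$ and $\sin m\omega\to0$. Hence $E_3$ stays away from zero, and $|E_3/\sin m\omega|\to\infty$.

Since $g_\sigma(t)=\varphi^{-1}\circ e_{1,\sigma_1}\circ e_{2,\sigma_2}\circ e_{3,+}^{-1}(\varphi(t+\omega))$, at $z_0$ we get
$$
\widehat g_\sigma(t)=\dot\varphi(t+\omega)-\dot\varphi(t+\sigma_1\alpha_0+\sigma_2\beta_0)
-\dot e_{3,+}(t)+\dot e_{2,\sigma_2}(t)+\dot e_{1,\sigma_1}(t+\sigma_2\beta_0).
$$
By part 3) of Lemma \ref{param}, the first two terms add up to a harmonic of amplitude at least $\frac12|E_3/\sin m\omega|$. The other three terms have bounded amplitudes. This proves the claim for large $m$.

We now fix $m$, requiring also that $m\ge36Q_*$ and $m\ge3$. By the claim, $\T$ splits into $4m$ arcs on each of which either $|\widehat g_\sigma''|$ or $|\widehat g_\sigma'''|$ is bounded away from zero. By continuity, this holds with the same arcs and a uniform bound for all $z$ near $z_0$.

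\medskip

{\bf Step 4}. We show that, for $z$ near $z_0$, the operator $\cA_z$ is a bijection of $X$ and its inverse is tame.

By continuity and linearity, there is an integer $r\ge0$ such that $|\ell_3'(p)\dot v|\le C\|\dot v\|_r$ for $p$ near $1$. Put $s_0=r+4$. Near $z_0$, the four linear functionals that appear in $R$ are then bounded by $C\|y\|_{s_0-1}$.

All coefficients in (\ref{Kprime}) and (\ref{A}) are tame functions of $z$. So there are an integer $d$ and a neighborhood of $z_0$ on which, for every $s$, their $C^{s+1}$-norms do not exceed $C_sN_s$, where
$$
N_s=1+\|v\|_{s+d}.
$$
We may assume that $N_{s_0}\le2$ there. Below, $s\ge s_0-1$ is an integer, and $C_s$ does not depend on $z$.

Put
$$
B_s\zeta=\sum_\sigma w_\sigma\,(g_\sigma')^{s-1}\,\zeta\circ g_\sigma .
$$
Differentiate (\ref{Kprime}) $s-1$ times. Every term of $(\cK u)^{(s)}-B_su^{(s-1)}$ has one of two forms. It is either $w^{(s)}\cK u/w$, or $u^{(n)}\circ g_\sigma$, $n\le s-2$, times a product of derivatives of $w$, $w_\sigma/w$, $g_\sigma'$ of total order $s-1-n$. The standard interpolation inequalities, \cite[II.2.2]{Ha}, give
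$$
\|(\cK u)^{(s)}-B_su^{(s-1)}\|_0\le C_s\big(\|u\|_{s-2}+N_s\|u\|_0\big).
$$
Let $D$ be the Fourier multiplier with the symbol
$$
\widehat D(k)=-\frac1{2k\sin k\omega}\quad\text{for}\quad k=jm,\ |j|>\frac1{2\nu},
\qquad\widehat D(k)=0\quad\text{otherwise}.
$$
Then $(\Delta^{-1}y_*)^{(s-1)}$ differs from $Dy^{(s)}$ by a trigonometric polynomial of fixed degree, whose norm is at most $C_s\|y\|_0$. Also, $\|\Delta^{-1}y_*\|_{s-2}\le C\|y\|_{s-1}$. Hence, by (\ref{A}),
\begin{equation}\label{top}
\big\|(\cA_zy)^{(s)}-(I-B_sD)\,y^{(s)}\big\|_0\le C_s\big(\|y\|_{s-1}+N_s\|y\|_{s_0-1}\big).
\end{equation}
In particular, $\cA_z$ is bounded on the closure $X^s$ of $X$ in $H^s$, and its norm on $X^{s_0-1}$ is bounded uniformly in $z$.

By Lemma \ref{param}, $\|D\|\le\frac3{2m}$, so $6\|D\|\sum_\sigma\max|w_\sigma|\le36Q_*/m\le1$. Together with Step 3, this allows us to apply Lemma \ref{osc} on a neighborhood of $z_0$ that does not depend on $s$. We obtain
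$$
\|(B_sD)^2\zeta\|_0\le\tfrac12\|\zeta\|_0+C_s\|\zeta\|_{-1}.
$$
For $\tau\in[0,1]$, the identity $\zeta=(I+\tau B_sD)(I-\tau B_sD)\zeta+\tau^2(B_sD)^2\zeta$ now yields
$$
\|\zeta\|_0\le C_s\big(\|(I-\tau B_sD)\zeta\|_0+\|\zeta\|_{-1}\big).
$$
Taking $\zeta=y^{(s)}$ and using (\ref{top}), we get, for $s\ge s_0$,
\begin{equation}\label{apriori}
\|y\|_s\le C_s\big(\|(1-\tau)y+\tau\cA_zy\|_s+\|y\|_{s-1}+N_s\|y\|_{s_0-1}\big).
\end{equation}
The embedding $X^s\subset X^{s-1}$ is compact. So each operator $(1-\tau)I+\tau\cA_z$ on $X^s$ has a finite-dimensional kernel and a closed range. The index is constant along this path, \cite[IV.5]{Ka}. Hence $\cA_z$ is a Fredholm operator of index zero on every $X^s$, $s\ge s_0$.

Next, on a smaller neighborhood of $z_0$,
\begin{equation}\label{low}
\|y\|_{s_0}\le C\|\cA_zy\|_{s_0}.
\end{equation}
Otherwise there are $z_n\to z_0$ and $y_n$ with $\|y_n\|_{s_0}=1$ and $\|\cA_{z_n}y_n\|_{s_0}\to0$. Passing to a subsequence, we may assume that $y_n\to y$ in $X^{s_0-1}$. By (\ref{apriori}) with $\tau=1$ and $s=s_0$, we have $y\ne0$. The operators $\cA_{z_n}$ are uniformly bounded on $X^{s_0-1}$ and converge to $\cA_{z_0}$ on every smooth function. Hence $\cA_{z_0}y=0$, which contradicts Step 2.

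Thus $\cA_z$ is injective, and therefore bijective, on every $X^s$ with $s\ge s_0$. So it is bijective on $X$. Combining (\ref{apriori}), (\ref{low}) and the inequality $\|y\|_{s-1}\le\eta\|y\|_s+C_{s,\eta}\|y\|_{s_0}$, we arrive at the tame estimate
$$
\|\cA_z^{-1}f\|_s\le C_s\big(\|f\|_s+N_s\|f\|_{s_0}\big),\qquad s\ge s_0 .
$$
This estimate and the identity $\cA_{z'}^{-1}-\cA_z^{-1}=\cA_{z'}^{-1}(\cA_z-\cA_{z'})\cA_z^{-1}$ show that $\cA_z^{-1}f$ is continuous in $(z,f)$. By Step 2, equation (\ref{lin}) has a unique solution for every $z$ near $z_0$, and this solution is a tame function of $(z,f)$.

\medskip

{\bf Step 5}. Consider the map
$$
(\varepsilon,\alpha,v,\xi,\Theta)\,\mapsto\,\big(\varepsilon,\ \alpha,\ G(\varepsilon,\alpha,v,\xi)-\Theta\cos m\theta\big).
$$
It sends $(z_0,0)$ to $(0,\alpha_0,0)$. Its derivative is block triangular and, by Step 4, has a tame inverse near $(z_0,0)$. By Lemma \ref{NM}, equation (\ref{modified}) has a locally unique solution $v$, $\xi$, $\Theta$ that depends continuously on $(\varepsilon,\alpha)$ near $(0,\alpha_0)$. By (\ref{G0}) and uniqueness,
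$$
v(0,\alpha)=0,\qquad\xi(0,\alpha)=0,\qquad\Theta(0,\alpha)=\Theta_0(\alpha).
$$

Choose $\alpha_-<\alpha_0<\alpha_+$ as close to $\alpha_0$ as we wish, so that $\Theta_0(\alpha_-)\Theta_0(\alpha_+)<0$ and $\sin m\alpha\ne0$ on $[\alpha_-,\alpha_+]$. For every small $\varepsilon>0$, the numbers $\Theta(\varepsilon,\alpha_\pm)$ still have opposite signs. Hence $\Theta(\varepsilon,\alpha)=0$ for some $\alpha\in(\alpha_-,\alpha_+)$. For this $\alpha$ we have $F=0$, that is, (\ref{goal}) holds.

As $\varepsilon\to0$, the three functions we have found satisfy, uniformly in $\alpha\in[\alpha_-,\alpha_+]$,
\begin{align*}
p&=1+\varepsilon\cos m\theta+o(\varepsilon),\\
S(p,\ell_1)&=\mathrm{const}+\frac{2\varepsilon A_1\sin m\alpha}m\,\cos m\theta+o(\varepsilon),\\
S(p,\ell_3)&=\mathrm{const}+\frac{2\varepsilon A_3\sin m\omega}m\,\cos m\theta+o(\varepsilon),
\end{align*}
where $A_1$ and $A_3$ are evaluated at the circles. So they represent three nested ovals, which are $C^\infty$-close to the circles with the angles $\alpha$, $\beta$, $\omega$. These angles are as close to $\alpha_*$, $\beta_*$, $\omega_*$ as we wish when $m$ is large.

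None of the three functions is constant. Each oval is invariant under the rotation by $\frac{2\pi}m$, $m\ge3$, and the only ellipses with this property are the circles centered at the origin. Hence none of the ovals is an ellipse. Theorem \ref{main} now follows from the string case and Lemma \ref{maxfun}, and Theorem \ref{outer} follows from the area case. \qed

\section{Appendix}

The first two lemmas below are known. We state them in the form in which they were used.

The spaces in this paper are finite products of copies of $\R$ and of subspaces of $C^\infty(\T)$ defined by the vanishing of some of the sine and cosine coefficients. They are tame Fr\'echet spaces in the sense of \cite{Ha}. A continuous map $P$ between open subsets of such spaces is {\it tame} if every point has a neighborhood on which $\|P(f)\|_s\le C_s(1+\|f\|_{s+d})$ for some $d$ and all large $s$. It is {\it smooth tame} if it is $C^\infty$ and all its derivatives are tame. Pointwise smooth operations, differentiation, composition of functions, and inversion of diffeomorphisms are smooth tame, and so are compositions of smooth tame maps, \cite[II.2]{Ha}.

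\begin{lemma}\label{NM}
{\rm(}{\bf Nash--Moser Theorem}, \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}{\rm)}. Let $P$ be a smooth tame map defined near $f_0$. Suppose that for all $f$ near $f_0$ and all $k$, the equation $P'(f)h=k$ has a unique solution $h$, and that the map $(f,k)\mapsto h$ is tame. Then $P$ maps a neighborhood of $f_0$ bijectively onto a neighborhood of $P(f_0)$, and the inverse map is smooth tame.
\end{lemma}

As usual, the implicit function theorem follows by adding the parameters to $P$ as extra components.

\begin{lemma}\label{herman}
{\rm(}Arnold, Moser, Herman; see \cite{He}{\rm)}. Let $\omega$ satisfy (\ref{dioph}). Every diffeomorphism $T$ close to the rotation by $2\omega$ can be written as
$$
T(\theta)=\lambda+\varphi(\varphi^{-1}(\theta)+2\omega),\qquad\lambda\in\R,\qquad\int_\T(\varphi-\id)=0,
$$
in a unique way with $(\lambda,\varphi)$ close to $(0,\id)$. The map $T\mapsto(\lambda,\varphi)$ is smooth tame.
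\end{lemma}

\begin{proof}
With $\dot\varphi=\varphi'\zeta$, the linearized equation is
$$
\zeta(t+2\omega)-\zeta(t)=\frac{\dot T(\varphi(t))-\dot\lambda}{\varphi'(t+2\omega)} .
$$
The right hand side must have mean zero, which determines $\dot\lambda$. By (\ref{dioph}), the Fourier series then gives $\zeta$ up to a constant, with the loss of one derivative. The constant is fixed by $\int_\T\varphi'\zeta=0$. This solution is tame, so Lemma \ref{NM} applies.
\end{proof}

\begin{lemma}\label{osc}
Let $\omega$ satisfy (\ref{dioph}). Let $D$ be a Fourier multiplier such that $\widehat D(0)=0$ and $|\widehat D(k)|\le|2k\sin k\omega|^{-1}$ for $k\ne0$. Consider four functions $w_\sigma$ and four maps $g_\sigma(t)=t+c_\sigma+\varepsilon\widehat g_\sigma(t)$, $c_\sigma\in\R$, and suppose that for some $C_1\ge1$,

1) $\|w_\sigma\|_{C^1}\le C_1$, $\|\widehat g_\sigma\|_{C^2}\le C_1$, and $C_1|\varepsilon|\le\frac12$,

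2) for each $\sigma$, the circle splits into at most $C_1$ arcs, on each of which either $|\widehat g_\sigma''|\ge1/C_1$ or $|\widehat g_\sigma'''|\ge1/C_1$,

3) $6\|D\|\sum_\sigma\max|w_\sigma|\le1$.

\noindent Then, for every integer $s\ge2$, the operator $B_s\zeta=\sum_\sigma w_\sigma(g_\sigma')^{s-1}\zeta\circ g_\sigma$ satisfies
$$
\|B_s\|_{L^2\to L^2}\le C_s,\qquad
\|(B_sD)^2\zeta\|_0\le\tfrac12\|\zeta\|_0+C_s\|\zeta\|_{-1},
$$
where $C_s$ depends only on $s$, $c_0$ and $C_1$.
\end{lemma}

\begin{proof}
A change of variables gives
$$
\|B_s\|\le(1+C_1|\varepsilon|)^{s}\sum_\sigma\max|w_\sigma| .
$$
This proves the first bound. If $C_1|\varepsilon|s\le1$, it also shows that $\|B_sD\|\le e/6<\frac12$, which gives the second one. So assume that $|\varepsilon|>1/(C_1s)$.

The entries of $B_s$ in the Fourier basis are
$$
b(k',k)=\frac1{2\pi}\sum_\sigma\int_\T w_\sigma\,(g_\sigma')^{s-1}\,e^{i(kg_\sigma(t)-k't)}\,dt .
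$$
The amplitudes are bounded by $C_s$ in $C^1$. Let $k\ne0$. On each arc from 2), the second or the third derivative of the phase is at least $|k|/(C_1^2s)$ in absolute value. By van der Corput's lemma, \cite[VIII.1.2]{St}, $|b(k',k)|\le C_s|k|^{-1/3}$. If $|k'|\ge4|k|$, the first derivative of the phase is at least $|k'|/2$ in absolute value, and one integration by parts gives $|b(k',k)|\le C_s/|k'|$. Altogether,
\begin{equation}\label{entries}
|b(k',k)|\le C_s\max(|k|,|k'|)^{-1/3}.
\end{equation}

For $\eta>0$, put $\Lambda=\{k:|\widehat D(k)|\ge\eta\}$. If $k\ne k'$ belong to $\Lambda$ and $|k|,|k'|\in[2^n,2^{n+1})$, then
$$
\frac{c_0}{|k-k'|}\le|\sin(k-k')\omega|\le|\sin k\omega|+|\sin k'\omega|\le\frac{2^{-n}}\eta .
$$
Hence each dyadic block contains at most $C(\eta,c_0)$ points of $\Lambda$.

Let $\Pi$ be the projection onto the frequencies in $\Lambda$, and let $\Pi_J$ be the projection onto those of them with $|k|>J$. Estimating the operator norm by the Hilbert--Schmidt norm and using (\ref{entries}), we get
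$$
\|\Pi B_s\Pi_J\|^2\le C_s\,C(\eta,c_0)^2\sum_{2^{n+1}>J}(n+1)\,2^{-2n/3}\ \longrightarrow\ 0\qquad\text{as}\quad J\to\infty .
$$
Since $\|(I-\Pi)D\|\le\eta$, for $J\ge1$ we have
$$
\|DB_sD\zeta\|_0\le\Big(2\eta\|D\|\,\|B_s\|+\|D\|^2\,\|\Pi B_s\Pi_J\|\Big)\|\zeta\|_0+2J\|D\|^2\|B_s\|\,\|\zeta\|_{-1}.
$$
Recall that $\|D\|\le1/(2c_0)$. Choose first $\eta$ and then $J$, depending only on $s$, $c_0$, $C_1$, so that the coefficient of $\|\zeta\|_0$ times $\|B_s\|$ is at most $\frac12$. As $(B_sD)^2=B_s\cdot DB_sD$, the lemma follows.
\end{proof}

\begin{thebibliography}{NRZ}

\bibitem[Am]{Am} E.~Y.~Amiran, {\it Caustics and evolutes for convex planar domains}, J. Differential Geom. {\bf 28} (1988), 345--357.

\bibitem[ADK]{ADK} A.~Avila, J.~De Simoi and V.~Kaloshin, {\it An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math. {\bf 184} (2016), 527--558.

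\bibitem[Ba]{Ba} D.~Bambusi, {\it Lyapunov center theorem for some nonlinear PDE's: a simple proof}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 29} (2000), 823--837.

\bibitem[BFG]{BFG} M.~Bialy, C.~Fierobe, A.~Glutsyuk, M.~Levi, A.~Plakhov and S.~Tabachnikov, {\it Open problems on billiards and geometric optics}, arXiv:2110.10750.

\bibitem[BM]{BM} M.~Bialy and A.~E.~Mironov, {\it The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann. of Math. {\bf 196} (2022), 389--413.

\bibitem[BL]{BL} {\it A convex counterexample to the Barker--Larman problem in dimension 4}, preprint, arXiv:2612.32525.

\bibitem[Ha]{Ha} R.~S.~Hamilton, {\it The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.

\bibitem[He]{He} M.~R.~Herman, {\it Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES {\bf 49} (1979), 5--233.

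\bibitem[Hu]{Hu} G.~Huang, {\it Interior caustics and rigidity near noncircular ellipses}, arXiv:2610.24848.

\bibitem[KS]{KS} V.~Kaloshin and A.~Sorrentino, {\it On the local Birkhoff conjecture for convex billiards}, Ann. of Math. {\bf 188} (2018), 315--380.

\bibitem[Ka]{Ka} T.~Kato, {\it Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[La]{La} V.~F.~Lazutkin, {\it The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. {\bf 7} (1973), 185--214.

\bibitem[NRZ]{NRZ} F.~Nazarov, D.~Ryabogin and A.~Zvavitch, {\it An asymmetric convex body with maximal sections of constant volume}, J. Amer. Math. Soc. {\bf 27} (2014), 43--68.

\bibitem[OA]{OA} OpenAI, {\it Rigidity of smooth billiards with a continuous caustic collar}, preprint, 2026, github.com/openai/math.

\bibitem[Po]{Po} H.~Poritsky, {\it The billiard ball problem on a table with a convex boundary---an illustrative dynamical problem}, Ann. of Math. {\bf 51} (1950), 446--470.

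\bibitem[St]{St} E.~M.~Stein, {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[Ta]{Ta} S.~Tabachnikov, {\it Geometry and billiards}, Student Mathematical Library {\bf 30}, Amer. Math. Soc., 2005.

\end{thebibliography}

\end{document}
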